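\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\CD{{\mathcal D}}
\newcommand\CF{{\mathcal F}}
\newcommand\CH{{\mathcal H}}
\newcommand\CK{{\mathcal K}}
\newcommand\CP{{\mathcal P}}
\newcommand\CT{{\mathcal T}}
\newcommand\HH{{\mathbf H}}
\newcommand\al{{\alpha}}
\newcommand\wti[1]{{\widetilde{#1}}}
\newcommand\af{\mathsf{aff}}
\newcommand\cc{\mathsf{cc}}
\newcommand\DS{\mathsf{DS}}
\newcommand\KZ{\mathsf{KZ}}
\newcommand\op{\mathsf{op}}
\newcommand\ev{\operatorname{ev}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\im{\operatorname{im}}
\newcommand\ind{\operatorname{ind}}
\newcommand\rank{\operatorname{rank}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\str{\operatorname{str}}
\newcommand\tr{\operatorname{tr}}

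\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{subsection}

\begin{document}

\title[A Dirac operator for affine Hecke algebras]{A Dirac operator for affine Hecke algebras and Bruhat--Tits buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Dirac operator for affine Hecke algebras with arbitrary positive parameters. It is an explicit first order differential operator on an alcove, with a trigonometric potential whose coupling constants are $i\log q/2\pi$. The Hecke algebra enters only through local boundary conditions. For a simply connected $p$-adic group it is an invariant differential operator on the Bruhat--Tits building. Its square is a constant minus a Casimir operator, whose eigenvalues are squared logarithms of the central character. We prove a Dirac inequality and an analogue of Vogan's conjecture. The main result is a $p$-adic counterpart of the theorem of Parthasarathy and Atiyah--Schmid: the space of square integrable harmonic spinors is zero or irreducible, a fixed point formula decides which and gives the formal degree, and every Iwahori-spherical discrete series representation is obtained. With coefficients in a type, the same operator realizes all discrete series of a tame semisimple group whose Weyl group has order prime to $p$.
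\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
By the theorems of Parthasarathy \cite{P} and Atiyah--Schmid \cite{AS}, each discrete series representation of a real semisimple group is a space of square integrable harmonic spinors on the symmetric space. A reductive $p$-adic group has a building in place of the symmetric space. However, no Lie algebra acts on its representations, so it has no evident Casimir or Dirac operator.

Barbasch, Ciubotaru and Trapa \cite{BCT} found both operators after a degeneration, in Lusztig's graded affine Hecke algebra $\bH$. Ciubotaru, Opdam and Trapa \cite{COT} then built analytic models for $\bH$ and realized its discrete series in the index of a global Dirac operator. Those models carry no action of the $p$-adic group or of its affine Hecke algebra $\CH$. When Ciubotaru and Opdam classified the discrete series of $\CH$ by ``Dirac induction'', they pointed out that no Dirac operator for $\CH$ was known \cite[section 2.2]{CO}. Their induction map is assembled from the graded ones by Lusztig's reduction theorems.

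This paper supplies the missing operator and proves the theorem of Parthasarathy and Atiyah--Schmid for it. The operator is given by one formula for all root systems and all parameters. Its definition uses only finite Hecke algebras, and does not involve a choice of central character.

\subsection{}
Let $W_\af=Q\rtimes W$ be an affine Weyl group acting on a Euclidean space $V$, with open alcove $C$. Let $\Gamma=W_\af\rtimes\Sigma$, where $\Sigma$ is a finite group of symmetries of $C$, and let $\CH$ be the Hecke algebra of $\Gamma$ with parameters $q_H>0$ attached to the walls $H$. Write $s_H$ for the reflection in $H$, $a_H$ for the signed distance to $H$ which is positive on $C$, and $n_H$ for the gradient of $a_H$.

A \emph{spinor module} is a finite-dimensional graded unitary $\Gamma$-module $M=M^+\oplus M^-$ with an equivariant Clifford multiplication $c$. For an $\CH$-module $X$ and an orthonormal basis $\{\xi_l\}$ of $V$, the Dirac operator acts on functions $\psi:C\to X\otimes M$ by
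\begin{equation}\label{e:D}
D_M=\sum_l c(\xi_l)\,\partial_{\xi_l}+i\sum_H\kappa_H\,\frac{c(n_H)s_H}{a_H(x)},\qquad \kappa_H=\frac{\log q_H}{2\pi}.
\end{equation}
Here $c$ and $s_H$ act on $M$, and each family of parallel walls is summed symmetrically.

The module $X$ enters through the boundary conditions. If $H$ is a wall of $C$ and $s=s_H$, let $\varepsilon_s\in\CH$ be the sign of the corresponding Iwahori--Matsumoto generator. We require that $a_H^{\,i\kappa_H\varepsilon_s}\psi$ extend smoothly across $H$, equivariantly for the involution $\varepsilon_s\otimes s$. There are similar conditions on the smaller faces (Definition \ref{d:smooth}).

Suppose that $X$ is a space of functions on the chambers of a building. Then $\psi$ is an $M$-valued function on the building. The involution $\varepsilon_s$ is $1$ on the mean over the chambers through a panel and $-1$ on the complement. Thus $D_M$ is an invariant differential operator on the building, with local gluing conditions.

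Central characters of $\CH$ are orbits in the torus $\bT=\operatorname{Hom}(Q,\bC^\times)$.

\begin{theorem}\label{t:A}
Let $M$ be an irreducible spinor module. Let $X$ be an irreducible $\CH$-module with central character $\cc(X)=\Gamma\cdot\sigma e^{\lambda}$, where $\sigma$ is unitary and $\lambda\in V$.
\begin{enumerate}
\item With the constant $\Omega_M\ge0$ of \eqref{e:OmegaM},
\begin{equation}\label{e:square}
D_M^2=-L_M+\Omega_M,\qquad L_M=\Delta+\sum_H\frac{\kappa_H(\kappa_H-is_H)}{a_H(x)^2}.
\end{equation}
\item The generalized eigenspaces of $L_M$ are finite-dimensional, and their sum is dense in $L^2$. Every eigenvalue has the form $\langle\Lambda,\Lambda\rangle$, where $\Lambda\in V_\bC$ and $e^{\Lambda}\in\chi\cdot\cc(X)$ for a weight $\chi$ of $Q$ on $M$. Its real part is at most $|\lambda|^2$.
\item If $X$ is unitary and $|\lambda|^2$ is an eigenvalue of $L_M$, then $|\lambda|^2\le\Omega_M$.
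\item If $\ker D_M/(\ker D_M\cap\im D_M)\neq0$, then $\cc(X)$ is determined by $M$.
\end{enumerate}
\end{theorem}

So $L_M$ plays the role of the Casimir operator. Parts (1), (3) and (4) are the analogues of Parthasarathy's formula, the Dirac inequality and Vogan's conjecture.

\subsection{}
We turn to the discrete series. Call $\gamma\in\Gamma$ elliptic if its linear part $\bar\gamma$ satisfies $\det(1-\bar\gamma)\ne0$. There are finitely many elliptic classes, and each has a representative fixing a point of $\overline C$. The group algebra of the stabilizer of that point is isomorphic to a finite Hecke subalgebra of $\CH$ (Lemma \ref{l:mb}). Let $\gamma_q\in\CH$ be the image of $\gamma$. With $\tau$ the canonical trace of $\CH$ and $\str_M=\tr_{M^+}-\tr_{M^-}$, put
\begin{equation}\label{e:d}
d(M)=\sum_{[\gamma]\ \mathrm{elliptic}}\frac{\tau(\gamma_q)\,\str_M(\gamma)}{|Z_\Gamma(\gamma)|\,\det(1-\bar\gamma)}.
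\end{equation}
The numbers $\tau(\gamma_q)$ are computed from characters of finite groups and Schur elements of finite Hecke algebras. Reversing the grading of $M$ changes the sign of $d(M)$.

We say that $M$ has \emph{finite order} if $Q$ acts on it through a finite quotient. For irreducible $M$ this is automatic when $d(M)\neq0$.

\begin{theorem}\label{t:B}
\begin{enumerate}
\item There is a canonical bijection $M\mapsto X_M$ from the irreducible spinor modules with $d(M)>0$ onto the discrete series of $\CH$. The formal degree of $X_M$ is $d(M)$.
\item Assume that the parameters are nonresonant (Definition \ref{d:nonres}). This holds whenever they are rational powers of one algebraic number. Let $M$ be irreducible of finite order, and consider the $L^2$-solutions of $D_M\psi=0$ with values in $\ell^2(\CH)\otimes M$. If $d(M)=0$, the only solution is zero. If $d(M)>0$, all solutions are smooth and even, and they form the irreducible right $\CH$-module $X_M^*$.
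\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:C}
Let $G$ be the group of rational points of a connected semisimple group over a nonarchimedean local field of residual characteristic $p$.
\begin{enumerate}
\item Suppose that the group is simply connected, and let $I$ be an Iwahori subgroup. If $M$ is irreducible and $d(M)>0$, the square integrable solutions of $D_M\psi=0$ on the building form an irreducible discrete series representation of $G$, of formal degree $d(M)/\mathrm{vol}(I)$. Every discrete series representation with $I$-fixed vectors arises from exactly one such $M$.
\item Suppose that the group splits over a tame extension and that $p$ does not divide the order of its absolute Weyl group. Then every discrete series representation of $G$ is the $L^2$-kernel of an operator \eqref{e:D}, with $X$ the unitary representation induced from a type.
\end{enumerate}
\end{corollary}

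\subsection{}
The proofs rest on one observation. The affine Knizhnik--Zamolodchikov (KZ) equation with \emph{imaginary} coupling has monodromy with \emph{positive} Hecke parameters, and its parallel transport along the real alcove is unitary. Using it as a gauge transformation, we turn $D_M$ into an operator which is triangular on Fourier series. On the constant term it is the operator of \cite{BCT}. The other Fourier modes are kept out of the kernel by the Gelfond--Schneider theorem.

Several of the tools come from the theory of hypergeometric functions. The operator $L_M$ is a Calogero--Sutherland Hamiltonian with spin. Its relation with affine Hecke algebras through monodromy is due to Heckman and Opdam \cite{HO}. That the affine KZ equation realizes Lusztig's reduction is due to Cherednik \cite{Che}; see also \cite{VV}. We prove the version we need, which allows any unitary part of the central character. The operators of section \ref{s:fourier} are variants of those of Heckman \cite{H} and Cherednik, and twisted forms of them appear in \cite{BFV,SSV}.

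We use the Plancherel theorem of \cite{O}, the vanishing of extensions between discrete series \cite{OS}, Lusztig's reduction theorem, and the graded form of Vogan's conjecture. Theorem \ref{t:B}(1) is a version of the classification in \cite{CO}, and \eqref{e:d} is a version of the Euler--Poincar\'e formula for formal degrees \cite{SS,R}. What is new is the operator, its spectral theory, and the determination of its kernel.

The analogy with real groups has two limits. The operator $D_M$ is not symmetric, and its eigenvalues need not be real. Also, we do not determine the kernel for resonant parameters. These do not occur in Corollary \ref{c:C}.

\begin{notation}
The inner product of $V$ is extended bilinearly to $V_\bC$. For $\lambda\in V_\bC$, $e^\lambda\in\bT$ is the character $v\mapsto e^{\langle\lambda,v\rangle}$. Translation by $v$ is written $t_v$. A superscript on an operator indicates the module on which it acts.
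\end{notation}

\section{Preliminaries: Hecke algebras}

\subsection{The affine Weyl group}
Let $R$ be a reduced crystallographic root system spanning $V$, with positive roots $R^+$, Weyl group $W$ and root lattice $Q$. We assume that the inner product is rational on $Q$, and put $\al^\vee=2\al/\langle\al,\al\rangle$. The walls are $H_{\al,j}=\{x:\langle x,\al^\vee\rangle=j\}$ for $\al\in R^+$ and $j\in\bZ$, with reflections $s_{\al,j}=t_{j\al}s_\al$. The alcove $C$ is given by $0<\langle x,\al^\vee\rangle<1$ for all $\al\in R^+$.

The finite group $\Sigma$ acts on $V$ by isometries preserving $C$, not necessarily faithfully. The function $H\mapsto q_H$ is assumed to be $\Gamma$-invariant. In particular $q_{\al,j}$ depends on $j$ only through its parity.

A $\Gamma$-module $M$ is \emph{bounded} if it is the direct sum of its $Q$-eigenspaces $M_\sigma$ for unitary $\sigma\in\bT$. On such a module set
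\begin{equation}\label{e:T}
\bar s_\al=\lim_{J\to\infty}\frac1{2J+1}\sum_{|j|\le J}\log(q_{\al,j})\,s_{\al,j},\qquad
T_\xi=\frac12\sum_{\al\in R^+}\langle\xi,\al^\vee\rangle\,\bar s_\al .
\end{equation}
With $\bar s_{-\al}=\bar s_\al$ we have $\gamma\bar s_\al\gamma^{-1}=\bar s_{\bar\gamma\al}$. In particular $\bar s_\al$ commutes with $Q$. On $M_\sigma$ it equals $k_{\sigma,\al}s_\al$, where
\[
k_{\sigma,\al}=\tfrac12(\log q_{\al,0}\pm\log q_{\al,1})\ \text{ if }\sigma(\al)=\pm1,\qquad k_{\sigma,\al}=0\ \text{ otherwise.}
\]

\subsection{The affine Hecke algebra $\CH$}
The algebra $\CH$ has a basis $\{N_\gamma\}_{\gamma\in\Gamma}$, with $N_\gamma N_{\gamma'}=N_{\gamma\gamma'}$ when the lengths add, and $(N_s-q_s^{1/2})(N_s+q_s^{-1/2})=0$ for simple reflections $s$. Equivalently,
\[
N_s=\varepsilon_s\,e^{\pi\kappa_s\varepsilon_s},\qquad\varepsilon_s^2=1.
\]
The involution $N_\gamma^*=N_{\gamma^{-1}}$ and the trace $\tau(N_\gamma)=\delta_{\gamma,1}$ define the Hilbert space $\ell^2(\CH)$.

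The Bernstein elements $\theta_v$, $v\in Q$, are multiplicative in $v$, with $\theta_v=N_{t_v}$ for dominant $v$. Irreducible modules are finite-dimensional. The $\theta$-weights of an irreducible module $X$ lie in a single $\Gamma$-orbit $\cc(X)\subset\bT$.

The Plancherel measure $\mu$ is defined by $\tau=\int\tr_X\,d\mu(X)$, so that $\ell^2(\CH)=\int X\otimes X^*\,d\mu(X)$. Its atoms form the discrete series $\DS$, and their masses are the formal degrees.

\begin{theorem}[{\cite[Theorem 4.43]{O}, \cite[Theorem 3.8]{OS}}]\label{t:known}
\begin{enumerate}
\item The set $\DS$ is finite. The image under $\cc$ of the restriction of $\mu$ to the complement of $\DS$ is absolutely continuous with respect to a finite sum of Haar measures on translates of compact subtori of $\bT$ of positive dimension.
\item If $X,X'\in\DS$, then $\Ext_\CH^j(X,X')=0$ for $j>0$.
\end{enumerate}
\end{theorem}

The references treat $\Sigma=1$. The general case follows because $\ell^2(\CH)$ restricts to a multiple of the regular representation of the Hecke algebra of $W_\af$, and $\Ext_\CH$ is the space of $\Sigma$-invariants in the $\Ext$ group of that subalgebra.

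\subsection{The graded affine Hecke algebras}\label{s:graded}
It is convenient to treat all the graded algebras attached to $\CH$ at once.

\begin{definition}
An \emph{$\HH$-module} is a bounded $\Gamma$-module $Y$ with operators $\wti\xi$, depending linearly on $\xi\in V$, such that
\begin{equation}\label{e:rel}
\gamma\,\wti\xi\,\gamma^{-1}=\wti{\bar\gamma\xi},\qquad[\wti\xi,\wti\eta]=-[T_\xi,T_\eta].
\end{equation}
It is \emph{unitary} if it has a $\Gamma$-invariant inner product for which each $\wti\xi$ is skew-adjoint.
\end{definition}

Suppose for a moment that $\Sigma=1$, and let $W_\sigma$ be the stabilizer of $\sigma$. Let $\bH_\sigma$ be the algebra generated by $W_\sigma$ and the $\wti\xi$, subject to \eqref{e:rel} with $\bar s_\al=k_{\sigma,\al}s_\al$. This is Drinfeld's presentation of the graded affine Hecke algebra of the root system $\{\al:s_\al\sigma=\sigma\}$, extended by the group of elements of $W_\sigma$ preserving its positive roots. The elements
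\[
\xi=\wti\xi+T_\xi
\]
generate Lusztig's subalgebra $S(V_\bC)$; compare \cite[section 3.2]{COT}. One has $\bH_\sigma=S(V_\bC)\otimes\bC[W_\sigma]$, with center $S(V_\bC)^{W_\sigma}$. The $\HH$-modules with $Q$-weights in $W\sigma$ are induced from their $\sigma$-eigenspaces. So they are the modules over the algebra $\HH_\sigma$ of square matrices of size $|W/W_\sigma|$ over $\bH_\sigma$.

Let $\Sigma$ be arbitrary again. It follows that on any $\HH$-module the operators $\xi$ commute with each other and with $Q$, and that $(\bC[Q]\otimes S(V_\bC))^W$ commutes with $W_\af$ and with all $\wti\xi$. Replacing $R^+$ by $wR^+$ replaces the operator $\xi$ by $w\circ w^{-1}(\xi)\circ w^{-1}$. Hence the Casimir operator
\[
\Omega=\sum_l\xi_l^2
\]
is independent of $R^+$ and commutes with $\Gamma$.

A \emph{weight} of $Y$ is a joint eigenvalue $(\sigma,\lambda)\in\bT\times V_\bC$ of $Q$ and the operators $\xi$. We call $Y$ \emph{real} if it is finite-dimensional and $\lambda\in V$ for all its weights.

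The dual $Y^*$ and the Hermitian dual $Y^h$ are $\HH$-modules, on which $\wti\xi$ acts by minus its transpose and minus its adjoint. The operator $\xi$ then acts by minus the transpose, or adjoint, of the operator $\xi$ attached to $-R^+$. So if $Y$ is real, both duals are real and have the same eigenvalues of $\Omega$.

\begin{theorem}[{\cite[sections 8 and 9]{L}, \cite[section 2.1]{S}}]\label{t:lusztig}
Let $\Sigma=1$, let $\sigma$ be unitary and let $\lambda\in V$. The completion $\widehat\CH$ of $\CH$ at the central character $W\sigma e^\lambda$ is isomorphic to the completion $\widehat\HH$ of $\HH_\sigma$ at $W_\sigma\lambda$, by a map which sends $z\in Z(\CH)=\bC[\bT]^W$ to the expansion of $\lambda'\mapsto z(\sigma e^{\lambda'})$.
\end{theorem}

\section{Preliminaries: the algebraic Dirac operator}

\subsection{Spinor modules}

\begin{definition}
A \emph{spinor module} is a finite-dimensional $\bZ/2\bZ$-graded Hilbert space $M$ with an even unitary action of $\Gamma$ and odd skew-adjoint operators $c(\xi)$, linear in $\xi\in V$, such that $c(\xi)^2=-|\xi|^2$ and $\gamma c(\xi)\gamma^{-1}=c(\bar\gamma\xi)$. We write $M^\op$ for $M$ with the opposite grading.
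\end{definition}

Every spinor module is a sum of irreducible ones, and the $Q$-weights of an irreducible one form a single orbit. The definition avoids a distinction according to the parity of $\dim V$. For $\Sigma=1$ and trivial action of $Q$, it gives the coefficient spaces built from $E\otimes S^\pm$ in \cite[section 6.3]{COT}.

The operator $c(n_H)s_H$ is a self-adjoint involution which anticommutes with every $c(\xi)$. Put
\begin{equation}\label{e:OmegaM}
\CT_M=\sum_lc(\xi_l)T_{\xi_l}^M=\frac12\sum_{\al\in R^+}c(\al^\vee)\bar s_\al,\qquad\Omega_M=\CT_M^2 .
\end{equation}
Then $\CT_M$ is self-adjoint and anticommutes with every $c(\xi)$. We shall see in Proposition \ref{p:square} that $\Omega_M$ commutes with $\Gamma$. It is therefore a nonnegative scalar when $M$ is irreducible.

\subsection{The square and Vogan's conjecture}
For an $\HH$-module $Y$ consider the operator
\[
\CD=\sum_l\wti\xi_l\otimes c(\xi_l)\quad\text{on }(Y\otimes M)^\Gamma .
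\]
It is odd, and it is self-adjoint if $Y$ is unitary. The next lemma is a form of \cite[Theorem 3.5]{BCT}.

\begin{lemma}\label{l:algsquare}
$\CD^2=-\Omega\otimes1+1\otimes\Omega_M$.
\end{lemma}

\begin{proof}
On invariant vectors $T_\xi^Y=T_\xi^M$, so $\CD$ is the restriction of $\sum_l\xi_l\otimes c(\xi_l)-1\otimes\CT_M$. The two terms anticommute, and the first has square $-\Omega\otimes1$.
\end{proof}

\begin{theorem}[{\cite[Theorem 3.2]{COT}, \cite[section 3]{C}}]\label{t:vogan}
Let $\Sigma=1$, let $M$ be irreducible, and let $\sigma^{-1}$ be a weight of $Q$ on $M$. There is $\lambda_M\in V_\bC$ with the following property. For every $\HH$-module $Y$ and every $z\in S(V_\bC)^{W_\sigma}$, the operator $z-z(\lambda_M)$ on $(Y\otimes M)^\Gamma=(Y_\sigma\otimes M_{\sigma^{-1}})^{W_\sigma}$ maps $\ker\CD$ into $\im\CD$.
\end{theorem}

The references state this as an identity $z\otimes1=\rho(\zeta(z))+\CD a+a\CD$ in the tensor product of $\bH_\sigma$ with the Clifford algebra; the second covers extended algebras. Here $a$ is odd and $W_\sigma$-invariant, $\zeta$ is a homomorphism into the even central elements of the group algebra of the pin cover of $W_\sigma$, and $\rho$ is the diagonal embedding. On invariant vectors $\rho(\wti w)$ acts by $c(\wti w)w^{-1}\in\End(M_{\sigma^{-1}})$. So $\rho(\zeta(z))$ acts by a character of $z$ depending only on $M$, and this defines $\lambda_M$.

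\section{The Dirac operator}

\subsection{The potential}
For a finite-dimensional bounded $\Gamma$-module, define the matrix valued function
\[
A_\xi(x)=\sum_H\kappa_H\frac{\langle n_H,\xi\rangle}{a_H(x)}\,s_H
=\sum_{\al\in R^+}\langle\xi,\al^\vee\rangle\lim_{J\to\infty}\sum_{|j|\le J}\frac{\kappa_{\al,j}\,s_{\al,j}}{\langle x,\al^\vee\rangle-j}.
\]

\begin{lemma}\label{l:A}
The function $A_\xi$ is meromorphic on $V_\bC$, and $\gamma A_\xi(x)\gamma^{-1}=A_{\bar\gamma\xi}(\gamma x)$. For strictly dominant $y$ we have $A_\xi(x\pm iry)\to\mp iT_\xi$ as $r\to+\infty$, uniformly in $x\in V$. Moreover
\begin{equation}\label{e:curv}
[A_\xi(x),A_\eta(x)]=-[T_\xi,T_\eta].
\end{equation}
\end{lemma}

\begin{proof}
The matrix entries are finite combinations of the functions
\[
\sum_j\frac1{w-j}=\pi\cot\pi w,\qquad\sum_j\frac{e^{2\pi i\vartheta j}}{w-j}=\frac{2\pi i\,e^{2\pi i\vartheta w}}{e^{2\pi iw}-1}\quad(0<\vartheta<1),
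\]
with $w=\langle x,\al^\vee\rangle$. These sums do not change when the center of summation is moved. As $\Im w\to\pm\infty$, the first tends to $\mp\pi i$ and the second to $0$. This proves everything except \eqref{e:curv}.

Near a generic point of a wall $H$, write $A_\xi=\kappa_H\langle n_H,\xi\rangle s_H/a_H+A'_\xi$ with $A'_\xi$ holomorphic. The only singular term of $[A_\xi,A_\eta]$ is $\kappa_H[s_H,A'_\zeta]/a_H$, where $\zeta=\langle n_H,\xi\rangle\eta-\langle n_H,\eta\rangle\xi$. Since $\zeta$ is parallel to $H$, equivariance shows that $A'_\zeta(x)$ commutes with $s_H$ for $x\in H$. So the commutator is holomorphic on $V_\bC$.

It is bounded outside every $\delta$-neighborhood of the complexified walls. By the maximum principle on discs in a fixed regular direction, it is bounded everywhere. Hence it is constant, and its value is its limit $(-i)^2[T_\xi,T_\eta]$.
\end{proof}

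\begin{proposition}\label{p:square}
For every spinor module $M$, the identity \eqref{e:square} of differential operators holds on $C$, and $\Omega_M$ commutes with $\Gamma$.
\end{proposition}

\begin{proof}
Write $D_M=D_0+i\mathsf A$, where $D_0=\sum c(\xi_l)\partial_{\xi_l}$ and $\mathsf A=\sum c(\xi_l)A_{\xi_l}$. Since $\mathsf A$ anticommutes with every $c(\xi)$,
\[
D_M^2=-\Delta+i\sum_lc(\xi_l)(\partial_{\xi_l}\mathsf A)-\mathsf A^2=-\Delta+i\sum_H\frac{\kappa_Hs_H}{a_H^2}-\mathsf A^2 .
\]
Near a generic point of $H$ write $\mathsf A=\kappa_Hc(n_H)s_H/a_H+\mathsf A'$. On $H$ the operator $\mathsf A'$ commutes with $s_H$, so it anticommutes with $c(n_H)s_H$. Therefore $\mathsf A^2-\sum_H\kappa_H^2/a_H^2$ has no poles. As in Lemma \ref{l:A} it is constant, equal to its limit $(-i\CT_M)^2=-\Omega_M$. Being constant and equivariant, it commutes with $\Gamma$.
\end{proof}

\subsection{KZ systems}
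For $b\in\overline C$ let $\Gamma_b$ be its stabilizer, and let $\CH_b$ be the subalgebra of $\CH$ spanned by the $N_\gamma$ with $\gamma\in\Gamma_b$.

Let $\Gamma'$ be $\Gamma$ or one of the $\Gamma_b$, and let $Y$ be a finite-dimensional $\Gamma'$-module. A \emph{KZ system} is an integrable $\Gamma'$-equivariant system $\partial_\xi\Phi=B_\xi(x)\Phi$ on $V_\bC$, with values in $Y$, such that near any point the function
\[
B_\xi-i\sum_H\kappa_H\langle n_H,\xi\rangle s_H/a_H
\]
is holomorphic. The sum is over the walls through that point with $s_H\in\Gamma'$.

Let $X$ be the space of solutions on $C$, and let $\ev_x:X\to Y$ be evaluation at $x$. For $\gamma\in\Gamma'$ and $\Phi\in X$, the function $x\mapsto\gamma\Phi(\gamma^{-1}x)$ is a solution on $\gamma C$. Continue it to $C$ along a generic segment, going round each wall $H$ on the side where $\Im a_H>0$. Call the result $N_\gamma\Phi$.

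\begin{lemma}\label{l:mon}
The operators $N_\gamma$ satisfy the relations of $\CH$. Let $b$ be a generic point of a face $H\cap\overline C$ with $s=s_H\in\Gamma'$. Near $b$ the solutions are
\begin{equation}\label{e:frob}
\Phi(x)=P(x)\,a_H(x)^{i\kappa_Hs}\,y\qquad(y\in Y),
\end{equation}
with $P$ holomorphic and $P(b)=1$, and $\varepsilon_s$ acts by $y\mapsto sy$.
\end{lemma}

\begin{proof}
The paths satisfy the braid relations \cite{vdL}. The eigenvalues $\pm i\kappa_H$ of the residue do not differ by a nonzero integer. So there is a unique $P$ as in \eqref{e:frob}, and uniqueness gives $sP(sx)s=P(x)$. Along the path defining $N_s$, the function $-a_H$ continues to $e^{-\pi i}a_H$. Thus $N_s$ acts by $y\mapsto se^{\pi\kappa_Hs}y$.
\end{proof}

The basic example is the rational system $\partial_\xi U=i\sum_{H\ni b}\kappa_H\langle n_H,\xi\rangle a_H^{-1}s_H\,U$, with values in $\bC[\Gamma_b]$. Its coefficients are skew-adjoint at real points, so it has a solution $U_b$ on $C$ with unitary values. The equation $N_\gamma U_b=U_b\,m_b(N_\gamma)$ defines a homomorphism $m_b:\CH_b\to\bC[\Gamma_b]$. The following fact is well known.

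\begin{lemma}\label{l:mb}
The map $m_b$ is an isomorphism.
\end{lemma}

\begin{proof}
Replace $q$ by $q^r$, $0\le r\le1$. The algebras $\CH_b$ remain semisimple, since $\tau$ is a faithful positive trace. Each irreducible $\Gamma_b$-module gives a continuous family of $\CH_b$-modules. The space of homomorphisms between two such families is the image of a continuously varying idempotent, so its dimension is the same as at $r=0$. Hence the irreducible $\Gamma_b$-modules stay irreducible and inequivalent. So $m_b$ is onto, and the two algebras have equal dimension.
\end{proof}

Put
\[
u_b(x)=m_b^{-1}(U_b(x))\in\CH_b,\qquad\gamma_q=m_b^{-1}(\gamma)\quad(\gamma\in\Gamma_b).
\]
The functions $u_b^{\pm1}$ are bounded on $C$. Another choice of $U_b$ multiplies $u_b$ on the left by a constant, and conjugates the $\gamma_q$ by that constant. For a generic point $b$ of a face we may take $u_b=a_H^{\,i\kappa_H\varepsilon_s}$, and then $s_q=\varepsilon_s$.

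\begin{lemma}\label{l:compare}
Consider a KZ system for $\Gamma'$, and let $b\in\overline C$ satisfy $\Gamma_b\subset\Gamma'$. Then $P(x)=\ev_x\circ\,u_b(x)^{-1}$ extends to a holomorphic family of isomorphisms $X\to Y$ near $b$, with $P(\gamma x)\gamma_q=\gamma P(x)$ for $\gamma\in\Gamma_b$. In particular $\tr_Y(\gamma)=\tr_X(\gamma_q)$.
\end{lemma}

\begin{proof}
After continuation along the path defining $N_\gamma$, we have $\gamma\ev_{\gamma^{-1}x}=\ev_xN_\gamma$ and $\gamma_qu_b(\gamma^{-1}x)=u_b(x)N_\gamma$. Hence $\gamma P(\gamma^{-1}x)\gamma_q^{-1}=P(x)$. These paths generate the braid group of $\Gamma_b$. So $P$ is single valued and equivariant on the complement of the walls in a small complex ball around $b$.

By Lemma \ref{l:mon}, near a generic point of a face of $C$ through $b$, both $\ev_x$ and $u_b(x)$ are products of an invertible holomorphic factor and $a_H^{\,i\kappa_H\varepsilon_s}$. So $P^{\pm1}$ is holomorphic there. By equivariance and Hartogs' theorem, $P^{\pm1}$ is holomorphic on the ball.
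\end{proof}

\subsection{Smooth sections}\label{s:smooth}
Let $X$ be a Hilbert space on which $\CH$ acts by bounded operators, for instance a finite-dimensional module. We also allow $X=\CH$, in which case functions are required to have values in a finite-dimensional subspace. A \emph{section} is a function $\psi:C\to X\otimes M$ such that $\psi(\varsigma x)=(N_\varsigma\otimes\varsigma)\psi(x)$ for $\varsigma\in\Sigma$. The square integrable sections form the space $L^2(X,M)$.

\begin{definition}\label{d:smooth}
A section $\psi$ is \emph{smooth} if, for every $b\in\overline C$, the function $u_b\psi$ agrees near $b$ with a smooth function $f$ on a ball around $b$ satisfying
\[
f(\gamma x)=(\gamma_q\otimes\gamma)f(x)\qquad(\gamma\in\Gamma_b).
\]
The space of smooth sections is denoted by $C^\infty(X,M)$.
\end{definition}

On a building, $\CH_b$ mixes only the chambers which contain a given point of type $b$, so the condition is local. By Lemma \ref{l:compare}, applied to the rational system at $b$, the condition at $b$ implies the condition at all nearby points. Hence every equivariant $f$ supported in a small ball around $b$ defines a smooth section supported near $\Sigma b$.

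Let $N_\gamma$ act on the dual $X^*$ by the transpose of $N_{\gamma^{-1}}$, and let $c(\xi)$ act on the contragredient $M^*$ by minus its transpose. We write $(\ ,\ )$ for the resulting bilinear pairing.

\begin{proposition}\label{p:green}
The operator $D_M$ preserves $C^\infty(X,M)$. For $\psi\in C^\infty(X,M)$ and $\varphi\in C^\infty(X^*,M^*)$,
\begin{equation}\label{e:green}
\int_C(D_M\psi,\varphi)\,dx=\int_C(\psi,D_{M^*}\varphi)\,dx .
\end{equation}
\end{proposition}

\begin{proof}
We have $D_M=\sum c(\xi_l)(\partial_{\xi_l}+iA^M_{\xi_l})$. Let $f=u_b\psi$. Equivariance gives $(1\otimes s_H)f(x)=(s_H)_qf(s_Hx)$ for $H\ni b$. Using the differential equation of $u_b$, we find
\begin{equation}\label{e:local}
u_b(\partial_\xi+iA_\xi^M)\psi=\partial_\xi f-i\sum_{H\ni b}\kappa_H\langle n_H,\xi\rangle(s_H)_q\frac{f(x)-f(s_Hx)}{a_H(x)}+iA'_\xi f,
\end{equation}
where $A'_\xi$ is the contribution of the walls not through $b$. This is smooth, and its contraction with $c$ is equivariant.

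Since $c(n_H)$ and $s_H$ anticommute, $D_{M^*}$ is the formal transpose of $D_M$. Apply the divergence theorem on the part of $C$ at distance more than $\delta$ from the boundary. The flux through the face parallel to $H$ is, up to sign, the bounded function $(c(n_H)\psi,\varphi)$. Near a generic point of that face it equals $(a_H^{-2i\kappa_H\varepsilon_s}c(n_H)f,g)$, where $f$ and $g$ are smooth and their values on $H$ are fixed by $\varepsilon_s\otimes s$. The operator $a_H^{-2i\kappa_H\varepsilon_s}c(n_H)$ anticommutes with $\varepsilon_s\otimes s$. So the flux tends to zero pointwise as $\delta\to0$, and \eqref{e:green} follows by dominated convergence.
\end{proof}

\begin{definition}
A section $\psi\in L^2(X,M)$ is \emph{harmonic}, or an $L^2$-solution of $D_M\psi=0$, if $\int_C(\psi,D_{M^*}\varphi)\,dx=0$ for every $\varphi\in C^\infty(X^*,M^*)$ with values in a finite-dimensional subspace.
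\end{definition}

By \eqref{e:green}, smooth solutions are harmonic.

\section{The monodromy functor}

\subsection{The affine KZ equation}
Let $Y$ be a finite-dimensional $\HH$-module, and set
\[
\nabla_\xi=\partial_\xi+\wti\xi-iA^Y_\xi(x).
\]
These operators commute. Indeed $\partial_\xi A_\eta$ is symmetric in $\xi$ and $\eta$. So is $[\wti\xi,A_\eta]$, because $[\wti\xi,s_H]=2\langle n_H,\xi\rangle\wti n_Hs_H$. The remaining term $[\wti\xi,\wti\eta]-[A_\xi,A_\eta]$ vanishes by \eqref{e:rel} and \eqref{e:curv}. Thus $\nabla\Phi=0$ is a KZ system for $\Gamma$. We denote its $\CH$-module of solutions by $\KZ(Y)$.

\begin{theorem}\label{t:KZ}
\begin{enumerate}
\item The $\theta$-weights of $\KZ(Y)$, with multiplicity, are the $\sigma e^\lambda$, where $(\sigma,\lambda)$ runs over the weights of $Y$.
\item The functor $\KZ$ is an equivalence from real $\HH$-modules to finite-dimensional $\CH$-modules, and it preserves $\Ext$ groups.
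\item A real module $Y$ is unitary if and only if $\KZ(Y)$ is unitary.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Continue the solutions to the tube in which $\Im x$ is strictly antidominant. For dominant $v$, the path defining $N_{t_v}$ can be moved into this tube. So there $(\theta_v\Phi)(x)=t_v\Phi(x-v)$, for all $v\in Q$. By Lemma \ref{l:A}, $\nabla_\xi$ tends to $\partial_\xi+\xi$ as $\Im x$ goes to infinity along a ray in the tube. Hence $\ev_x\theta_v\ev_x^{-1}$ tends to $t_v\exp(v)$, where $v$ acts as an element of $S(V_\bC)$. The joint spectrum does not depend on $x$, which proves (1).

(2) Assume first that $\Sigma=1$, and keep the notation of Theorem \ref{t:lusztig}. Identify $\KZ(Y)$ with $Y$ by evaluation at a base point. The operators $N_\gamma$ are natural in $Y$. So on finite-dimensional $\widehat\HH$-modules they are given by a homomorphism $\phi:\CH\to\widehat\HH$.

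The algebra $\HH_\sigma$ is free of finite rank over $Z_0=S(V_\bC)^W$. The map $\phi$ is obtained by Taylor expansion from the holomorphic family of monodromy representations of the modules $\HH_\sigma/\mathfrak m\HH_\sigma$, where $\mathfrak m$ runs over the maximal ideals of $Z_0$. For generic $\mathfrak m$ this module is a sum of principal series. Each of these has weights $w(\sigma,\lambda')$, $w\in W$, with the $w(\sigma e^{\lambda'})$ distinct. By (1), an element $z\in Z(\CH)$ acts on it by the scalar $z(\sigma e^{\lambda'})$. By continuity, $\phi$ agrees on $Z(\CH)$ with the isomorphism $\Psi$ of Theorem \ref{t:lusztig}.

Thus $\phi$ extends to $\widehat\CH$, and $\phi\Psi^{-1}$ is an algebra endomorphism of $\widehat\HH$ which is linear over the center. Over the fraction field of the center it is an endomorphism of a central simple algebra, hence an automorphism. So it preserves the nondegenerate form $\tr(hh')$, where $\tr$ is the trace of the regular representation over the completion of $Z_0$. Since $\widehat\HH$ is free over that ring, $\det(\phi\Psi^{-1})^2=1$. Therefore $\phi:\widehat\CH\to\widehat\HH$ is an isomorphism.

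Every point of $\bT$ has a unique polar decomposition $\sigma e^\lambda$, and completion does not change $\Ext$ groups of finite-dimensional modules. This proves (2) for $\Sigma=1$. In general, the objects on either side are the $\Sigma$-equivariant objects of the category for $W_\af$, and $\KZ$ commutes with the action of $\Sigma$.

(3) For $x\in C$ the operator $A_\xi(x)$ is a real combination of reflections. So if $\Phi\in\KZ(Y)$ and $\Phi'\in\KZ(Y^h)$, the pairing of $\Phi(x)$ with $\Phi'(x)$ is constant on $C$. It is $\Sigma$-invariant. Letting $x$ tend to a face and using \eqref{e:frob}, we see that each $\varepsilon_s$ is self-adjoint for it. Hence $\KZ(Y^h)=\KZ(Y)^h$. By (2), the map $\ev_x$ gives a bijection between invariant sesquilinear forms on $\KZ(Y)$ and on $Y$, and it preserves positivity.
\end{proof}

\begin{remark}
Part (3) is the analogue for $\KZ$ of the results of \cite{BM,BC} on unitarity under Lusztig's reduction. The proof here does not use signature characters.
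\end{remark}

\section{The spectrum and Dirac cohomology}

\subsection{Fourier series}\label{s:fourier}
Let $Y$ be a real $\HH$-module. For $\nu\in V$ put $e_\nu(x)=e^{i\langle\nu,x\rangle}$. Let $\CF(Y)$ be the span of the functions $e_\nu y$, with $y\in Y$. It is a bounded $\Gamma$-module under $(\gamma\cdot f)(x)=\gamma f(\gamma^{-1}x)$. Define
\[
\widehat\xi=\nabla_\xi+iE_\xi,\qquad E_\xi f=\sum_H\kappa_H\frac{\langle n_H,\xi\rangle}{a_H}\,(s_H\cdot f).
\]
Explicitly,
\begin{equation}\label{e:hat}
\widehat\xi f(x)=\partial_\xi f(x)+\wti\xi f(x)-i\sum_H\kappa_H\langle n_H,\xi\rangle\,s_H\frac{f(x)-f(s_Hx)}{a_H(x)} .
\end{equation}

\begin{proposition}\label{p:F}
The operators $\widehat\xi$ make $\CF(Y)$ into an $\HH$-module, which contains $Y$ as the submodule of constant functions. It is filtered by the submodules $\CF_{\le r}$ spanned by the $e_\nu y$ with $|\nu|\le r$. Every weight of $\CF_{\le r}/\CF_{<r}$ is $W$-conjugate to
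\begin{equation}\label{e:weights}
(\sigma e^{-i\nu},\ \lambda+i\nu),
\end{equation}
for some weight $(\sigma,\lambda)$ of $Y$ and some $\nu\in V$ with $|\nu|=r$.
\end{proposition}

\begin{proof}
The walls orthogonal to $\al$ contribute to $\widehat\xi(e_\nu y)$ the term
\[
\langle\xi,\al^\vee\rangle\lim_{J\to\infty}\int_0^{\langle\nu,\al\rangle}e_{\nu-t\al^\vee}\sum_{|j|\le J}\kappa_{\al,j}\,e^{itj}s_{\al,j}\,y\ dt .
\]
The inner sum is a finite combination of translated Dirichlet kernels. The limit is therefore a finite sum over values of $t$, in which the endpoints count one half. Interior values give frequencies strictly shorter than $\nu$. So $\widehat\xi$ preserves $\CF(Y)$ and its filtration, and modulo $\CF_{<|\nu|}$ we have
\begin{equation}\label{e:triang}
\widehat\xi(e_\nu y)\equiv e_\nu\bigl(i\langle\nu,\xi\rangle+\wti\xi\bigr)y
+\frac12\sum_{\al\in R^+}\sgn\langle\nu,\al\rangle\,\langle\xi,\al^\vee\rangle\bigl(e_\nu\,\bar s_\al y+\bar s_\al\cdot(e_\nu y)\bigr).
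\end{equation}

The first relation in \eqref{e:rel} is clear. For the second, $[\nabla_\xi,\nabla_\eta]=0$. The commutator $[\nabla_\xi,E_\eta]$ is symmetric in $\xi$ and $\eta$, since the contribution of each wall is proportional to $\langle n_H,\xi\rangle\langle n_H,\eta\rangle$. Next,
\[
E_\xi E_\eta f=\sum_H\kappa_H\frac{\langle n_H,\xi\rangle}{a_H}\,E_{\bar s_H\eta}(s_H\cdot f),
\]
where $\bar s_H\eta=\eta-2\langle n_H,\eta\rangle n_H$. After antisymmetrizing we may replace $\bar s_H\eta$ by $\eta$. Thus $[E_\xi,E_\eta]f$ has at $x$ the same value as $[A_\eta(x),A_\xi(x)]\cdot f$, where $A$ is formed in the finite-dimensional $\Gamma$-module generated by $f$. By \eqref{e:curv} this is $[T_\xi,T_\eta]\cdot f$. Hence $[\widehat\xi,\widehat\eta]=-[T_\xi,T_\eta]$.

Finally let $\nu$ be antidominant, and add $T_\xi\cdot(e_\nu y)$ to \eqref{e:triang}. The terms of frequency $s_\al\nu\ne\nu$ cancel, leaving
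\[
(\widehat\xi+T_\xi)(e_\nu y)\equiv e_\nu\bigl(i\langle\nu,\xi\rangle+\wti\xi+T'_\xi\bigr)y .
\]
Here $T'$ is attached to the positive system $\{\al:\langle\nu,\al\rangle>0\}\cup\{\al\in R^+:\langle\nu,\al\rangle=0\}$. By section \ref{s:graded}, the weights on $e_\nu Y$ are $W$-conjugate to weights of the form \eqref{e:weights}. These subspaces generate $\CF_{\le r}/\CF_{<r}$ under $W$, and $(\bC[Q]\otimes S(V_\bC))^W$ commutes with $W$. The last claim follows.
\end{proof}

\begin{proposition}\label{p:gauge}
Let $X=\KZ(Y)$. The map $\psi\mapsto f$, $f(x)=(\ev_x\otimes1)\psi(x)$, identifies $C^\infty(X,M)$ with the smooth $\Gamma$-equivariant functions $V\to Y\otimes M$. It identifies $L^2(X,M)$ with the locally square integrable ones. The subspace
\[
\CP(X,M)=(\CF(Y)\otimes M)^\Gamma
\]
is dense in $L^2(X,M)$. On it $D_M$ is the algebraic Dirac operator $\CD$ of $\CF(Y)$, and $L_M$ is the Casimir operator $\Omega$ of $\CF(Y)$.
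\end{proposition}

\begin{proof}
Near $b\in\overline C$ we have $f=Pu_b\psi$, with $P$ as in Lemma \ref{l:compare}. This gives the first two claims. An equivariant function is a finite sum of quasi-periodic ones, so density follows from the theory of Fourier series.

The map $\ev$ transforms $\partial_\xi$ into $\nabla_\xi$. On equivariant functions $A_\xi^Mf=E_\xi f$. So $\partial_\xi+iA^M_\xi$ becomes $\widehat\xi$, and $D_M$ becomes $\CD$. The last claim follows by comparing Proposition \ref{p:square} with Lemma \ref{l:algsquare}.
\end{proof}

The frequencies that occur in $\CP(X,M)$ lie in finitely many cosets of a lattice. So each step of its filtration is finite-dimensional. On the graded piece of radius $r$, the eigenvalues of $L_M$ are
\begin{equation}\label{e:eigen}
\langle\lambda+i\nu,\lambda+i\nu\rangle=|\lambda|^2-r^2+2i\langle\lambda,\nu\rangle,
\end{equation}
where $(\sigma,\lambda)$ is a weight of $Y$, $|\nu|=r$, and $\sigma^{-1}e^{i\nu}$ is a weight of $Q$ on $M$. Consequently $\CP(X,M)$ is the direct sum of finite-dimensional generalized eigenspaces $\CP_a(X,M)$ of $D_M$, $a\in\bC$.

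\begin{lemma}\label{l:regular}
Let $X$ be finite-dimensional, let $\psi\in L^2(X,M)$, and let $F\ne0$ be a polynomial. Suppose that $\int_C(\psi,F(D_{M^*})\varphi)\,dx=0$ for all smooth $\varphi$. Then $\psi\in\CP(X,M)$ and $F(D_M)\psi=0$.
\end{lemma}

\begin{proof}
By Theorem \ref{t:KZ}, the preceding discussion applies to both $X$ and $X^*$. By \eqref{e:green}, $\CP_a(X,M)$ is orthogonal to $\CP_{a'}(X^*,M^*)$ for $a\ne a'$. By density, the pairing is perfect for $a=a'$. The section $\psi$ annihilates $\CP_a(X^*,M^*)$ whenever $F(a)\ne0$. So there is $\psi_0\in\bigoplus_{F(a)=0}\CP_a(X,M)$ which defines the same functional on $\CP(X^*,M^*)$. Density gives $\psi=\psi_0$, and then $F(D_M)\psi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:A}}
Part (1) is Proposition \ref{p:square}. Write $X=\KZ(Y)$. Then $Y$ is irreducible, and $\Omega$ acts on it by $|\lambda|^2$.

By \eqref{e:green} and Lemma \ref{l:regular}, every smooth generalized eigensection of $L_M$ lies in $\CP(X,M)$. Part (2) now follows from Proposition \ref{p:gauge}, formula \eqref{e:eigen} and Theorem \ref{t:KZ}(1), with $\Lambda=\lambda+i\nu$.

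By \eqref{e:eigen}, $|\lambda|^2$ is an eigenvalue of $L_M$ exactly when $(Y\otimes M)^\Gamma\ne0$. If $X$ is unitary, then so is $Y$, and $\CD$ is self-adjoint on this space. Its square is $\Omega_M-|\lambda|^2$, which proves (3).

For (4), the kernel of $D_M$ lies in $\CP(X,M)$, so $\ker\CD\not\subset\im\CD$ on that space. By averaging over $\Sigma$, the same holds on $(\CF(Y)\otimes M)^{W_\af}$. Fix an irreducible spinor submodule $M_0\subset M$ for $W_\af$. Since $M$ is a direct sum of $\Sigma$-translates of $M_0$, the same holds on $(\CF(Y)\otimes M_0)^{W_\af}$. Let $\sigma_0^{-1}$ be a weight of $Q$ on $M_0$. By Theorem \ref{t:vogan}, $(\sigma_0,\lambda_{M_0})$ is $W$-conjugate to a weight of $\CF(Y)$. By \eqref{e:weights},
\[
\cc(X)=\Gamma\cdot\sigma_0\,e^{\lambda_{M_0}}. 
\]
This depends only on $M$. \qed

\section{A realization of the discrete series}

\subsection{The constant term}
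For a finite-dimensional unitary $\CH$-module $X=\KZ(Y)$, let $K(X,M)$ be the kernel of $\CD$ on $(Y\otimes M)^\Gamma$. It is a graded subspace of $\ker D_M$.

Define a spinor module
\[
M_Y=Y^*\otimes\textstyle\bigwedge V_\bC,\qquad c(\xi)=\xi\wedge{}-\iota_\xi,
\]
where $\iota_\xi$ is contraction. It is the module induced from the $\Gamma$-module $Y^*$ by tensoring with the Clifford algebra.

\begin{lemma}\label{l:ext}
Let $X=\KZ(Y)$ and $X'=\KZ(Y')$ be in $\DS$, and suppose that $\Omega$ acts by the same scalar on $Y$ and $Y'$. Then $K(X',M_Y)$ has dimension $1$ if $X\cong X'$, and is zero otherwise.
\end{lemma}

\begin{proof}
The operators $\hat c(\xi)=i(\xi\wedge{}+\iota_\xi)$ define a second Clifford multiplication, which anticommutes with $c$. They make $M'=Y'\otimes\bigwedge V_\bC$ into a spinor module. So the space
\[
Z=(Y'\otimes Y^*\otimes\textstyle\bigwedge V_\bC)^\Gamma=(Y'\otimes M_Y)^\Gamma=(Y^*\otimes M')^\Gamma
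\]
carries two Dirac operators, $\CD_1=\sum\wti\xi_l^{\,Y'}c(\xi_l)$ and $\CD_2=\sum\wti\xi_l^{\,Y^*}\hat c(\xi_l)$. They anticommute, and they are self-adjoint by Theorem \ref{t:KZ}(3).

We claim that $\CD_1^2=\CD_2^2$. On $\bigwedge V_\bC$ we have $c(\al^\vee)s_\al=-i\hat c(\al^\vee)$. Abbreviating $\hat c(\xi_l)$ and $T_{\xi_l}$ to $\hat c_l$ and $T_l$, we get $\CT_{M_Y}=-i\sum\hat c_lT_l^{Y^*}$. For $z\in Z$, invariance gives $T_l^{Y^*}T_m^{Y^*}z=T_m^{M'}T_l^{M'}z$. Hence
\[
\Omega_{M_Y}z=-\sum_{l,m}\hat c_l\hat c_mT_m^{M'}T_l^{M'}z=-\sum_l\hat c_l\,\CT_{M'}T_l^{M'}z=\Omega_{M'}z .
\]
By Lemma \ref{l:algsquare}, $\CD_1^2-\CD_2^2=\Omega^{Y^*}-\Omega^{Y'}=0$.

Therefore $\delta=\CD_1-i\CD_2$ has square zero, and its cohomology is
\[
\ker\delta\cap\ker\delta^*=\ker\CD_1=K(X',M_Y).
\]
Write $\delta=d+d'$, where $d=\sum(\wti\xi_l^{\,Y'}+\wti\xi_l^{\,Y^*})\,\xi_l\wedge{}$ raises the exterior degree and $d'$ lowers it.

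The complex $(Z,d)$ is the Koszul complex computing $\Ext^\bullet(Y,Y')$; compare \cite{Ch}. Indeed, it is obtained by applying $\operatorname{Hom}(-,Y')$ to a sequence of projective $\HH$-modules induced from the $\Gamma$-modules $\bigwedge^jV_\bC\otimes Y$. That sequence is a complex, because the identity $\delta^2=\Omega^{Y^*}-\Omega^{Y'}$ holds for every $\HH$-module $Y'$ and its component of degree two is $d^2=0$. It resolves $Y$, because its associated graded for the degree filtration is the Koszul resolution over $S(V_\bC)$.

By Theorems \ref{t:known}(2) and \ref{t:KZ}(2), the number $\dim Z-2\rank d$ is therefore $1$ if $X\cong X'$ and $0$ otherwise. For $t\ne0$ the operator $d+td'$ is conjugate to a multiple of $\delta$, so $\rank d\le\rank\delta$. Since $\dim Z-2\rank\delta\ge0$, the two ranks are equal.
\end{proof}

\begin{proposition}\label{p:MX}
For each $X\in\DS$ there is an irreducible spinor module $M_X$ such that $K(X,M_X)$ is one-dimensional and even, and $K(X,M)=0$ for every irreducible $M$ other than $M_X$ and $M_X^\op$. If $X'\in\DS$ and $K(X',M_X)\neq0$, then $X'\cong X$.
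\end{proposition}

\begin{proof}
Suppose $M$ is irreducible and $K(X,M)\ne0$. Then there is a nonzero $\Gamma$-map from $Y^*$ to $M^+$ or $M^-$, so $M$ or $M^\op$ is a summand of $M_Y$. The first claim now follows from Lemma \ref{l:ext} with $X'=X$.

If $K(X',M_X)\ne0$, then $\Omega$ acts by $\Omega_{M_X}$ on both $Y$ and $Y'$, and $K(X',M_Y)\ne0$. Lemma \ref{l:ext} gives $X'\cong X$.
\end{proof}

\subsection{The continuous spectrum}

\begin{proposition}\label{p:cont}
Let $M$ be an irreducible spinor module.
\begin{enumerate}
\item For $\mu$-almost every $X\notin\DS$, the space $L^2(X,M)$ contains no nonzero harmonic section.
\item Let $\mathbf X=\int X\otimes\CK_X\,d\mu(X)$, where the $\CK_X$ form a measurable field of separable Hilbert spaces. The space of harmonic sections in $L^2(\mathbf X,M)$ is
\[
\bigoplus_{X\in\DS}\ker\bigl(D_M|_{\CP(X,M)}\bigr)\otimes\CK_X .
\]
\end{enumerate}
\end{proposition}

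\begin{proof}
(1) By Lemma \ref{l:regular} and Theorem \ref{t:A}, a nonzero harmonic section gives $\Lambda\in V_\bC$ with $\langle\Lambda,\Lambda\rangle=\Omega_M$ and $e^\Lambda\in\chi\cdot\cc(X)$, for one of finitely many $\chi$. The inverse image under the exponential map of a translate of a compact subtorus of positive dimension is a countable union of affine spaces $\Lambda_0+iV'$ with $0\ne V'\subset V$. On each of them $\langle\Lambda,\Lambda\rangle$ is a nonconstant polynomial, so its level sets have measure zero. Now apply Theorem \ref{t:known}(1).

(2) For $\varphi\in C^\infty(\CH,M^*)$ and a vector $u$ in an $\CH$-module, let $\varphi u$ be the image of $\varphi$ under $h\mapsto hu$. Every smooth section with values in a finite-dimensional subspace is a finite sum of sections $\varphi u$. To see this, use a fixed smooth $\Gamma$-invariant partition of unity to reduce to a section given by an equivariant function $g$ supported in a ball around $b$. Write $g=\sum u_k\otimes g_k$ with $M^*$-valued functions $g_k$, and average each term over $\Gamma_b$.

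For $\psi\in L^2(\mathbf X,M)$, the functional $u\mapsto\int_C(\psi,(D_{M^*}\varphi)u)\,dx$ on $\mathbf X^*$ is a vector $R_\varphi(\psi)\in\mathbf X$. It is obtained by integrating $\psi$ against finitely many bounded functions and applying elements of $\CH$. So it is computed fibrewise in the direct integral.

By the first paragraph, $\psi$ is harmonic if and only if $R_\varphi(\psi)=0$ for all $\varphi$. By \eqref{e:local}, $R_\varphi$ depends continuously on the functions $g_k$ in the $C^1$-norm. So countably many $\varphi$ suffice, and the same ones serve for every module. Hence $\psi$ is harmonic if and only if almost all its components are. Part (1) and Lemma \ref{l:regular} finish the proof.
\end{proof}

\subsection{The index and the formal degree}

\begin{lemma}\label{l:index}
For a finite-dimensional unitary module $X$,
\begin{equation}\label{e:index}
\dim K(X,M)^+-\dim K(X,M)^-=\sum_{[\gamma]\ \mathrm{elliptic}}\frac{\tr_X(\gamma_q)\,\str_M(\gamma)}{|Z_\Gamma(\gamma)|\,\det(1-\bar\gamma)} .
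\end{equation}
\end{lemma}

\begin{proof}
Let $X=\KZ(Y)$. Since $\CD$ is odd and self-adjoint, the left side is the graded dimension of $(Y\otimes M)^\Gamma$. This is the mean value over $\Gamma$ of $\tr_Y(\gamma)\str_M(\gamma)$.

If $\bar\gamma$ fixes a vector $\xi\neq0$, then $c(\xi)$ is an odd automorphism commuting with $\gamma$, so $\str_M(\gamma)=0$. If $\gamma$ is elliptic, its $Q$-conjugates form a coset of the sublattice $(1-\bar\gamma)Q$, which has index $\det(1-\bar\gamma)$ in $Q$. So its conjugacy class has density $1/(|Z_\Gamma(\gamma)|\det(1-\bar\gamma))$ in $\Gamma$. Finally $\tr_Y(\gamma)=\tr_X(\gamma_q)$ by Lemma \ref{l:compare}.
\end{proof}

If an elliptic element $\gamma$ has nonzero trace on a bounded module, it fixes a weight of $Q$. That weight is trivial on $(1-\bar\gamma)Q$, so it has finite order. Hence an irreducible $M$ with $d(M)\ne0$ has finite order. Likewise, by \eqref{e:index} and Proposition \ref{p:MX}, if $X=\KZ(Y)\in\DS$, then $Q$ acts on both $Y$ and $M_X$ through a finite quotient.

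\begin{proof}[Proof of Theorem \ref{t:B}(1)]
Let $M$ be irreducible, and integrate \eqref{e:index} against $\mu$. The right side becomes $d(M)$. By Proposition \ref{p:cont}(1),
\[
d(M)=\sum_{X\in\DS}\mu(\{X\})\bigl(\dim K(X,M)^+-\dim K(X,M)^-\bigr).
\]
By Proposition \ref{p:MX}, at most one $X\in\DS$ has $K(X,M)\ne0$. We obtain $d(M_X)=\mu(\{X\})=-d(M_X^\op)$, and $d(M)=0$ for all other irreducible $M$. So $X\mapsto M_X$ is a bijection onto the set of irreducible $M$ with $d(M)>0$. Its inverse is $M\mapsto X_M$.
\end{proof}

\subsection{The nonconstant Fourier modes}

\begin{definition}\label{d:nonres}
The parameters are \emph{nonresonant} if $\Omega_M-\Omega_{M'}$ is never a nonzero rational multiple of $\pi^2$, for irreducible spinor modules $M$ and $M'$ of finite order.
\end{definition}

There are countably many such modules, and replacing $q$ by $q^r$ multiplies $\Omega_M$ by $r^2$. So for any $q$, the parameters $q^r$ are nonresonant for all but countably many real $r$.

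\begin{lemma}\label{l:GS}
If all $q_H$ are rational powers of an algebraic number $\mathbf q>1$, then the parameters are nonresonant.
\end{lemma}

\begin{proof}
A spinor module of finite order is a module over the crossed product of the Clifford algebra with a finite group. This algebra is finite-dimensional and defined over $\overline\bQ$, and $\CT_M/\log\mathbf q$ is given by an element of it with algebraic coefficients. So $\Omega_M/(\log\mathbf q)^2$ is algebraic.

A resonance would therefore make $\log\mathbf q/\pi i$ algebraic. This number is a quotient of logarithms of the algebraic numbers $\mathbf q$ and $-1$. It is not real, so it is not rational. By the Gelfond--Schneider theorem it is transcendental.
\end{proof}

\begin{theorem}\label{t:kernel}
Assume that the parameters are nonresonant. Let $M$ be irreducible of finite order, and let $\mathbf X=\int X\otimes\CK_X\,d\mu(X)$. If $d(M)=0$, then $L^2(\mathbf X,M)$ contains no nonzero harmonic section. If $d(M)>0$, the space of harmonic sections is $K(X_M,M)\otimes\CK_{X_M}\cong\CK_{X_M}$, and it consists of smooth even sections.
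\end{theorem}

\begin{proof}
By Propositions \ref{p:MX} and \ref{p:cont}, it suffices to show that for $X=\KZ(Y)\in\DS$ the kernel of $D_M$ on $\CP(X,M)$ is $K(X,M)$. If it were larger, $\Omega_M$ would be an eigenvalue of $L_M$ on a graded piece of positive radius. Taking real parts in \eqref{e:eigen}, we would get
\[
|\nu|^2=|\lambda|^2-\Omega_M=\Omega_{M_X}-\Omega_M
\]
for some $\nu\ne0$ such that $e^{i\nu}$ is the product of a weight of $Q$ on $Y$ and a weight of $Q$ on $M$. Both weights have finite order. Hence $\nu\in2\pi\,\bQ\otimes Q$, and $|\nu|^2$ is a nonzero rational multiple of $\pi^2$. This contradicts nonresonance.
\end{proof}

Theorem \ref{t:B}(2) is the case $\CK_X=X^*$, together with Lemma \ref{l:GS}.

\subsection{Reductive $p$-adic groups}
Let $(J,\rho)$ be a type for a Bernstein component $\mathfrak s$ of $G$, and let $\mathbf X$ be the unitary representation of $G$ induced from $\rho$. Suppose that the endomorphism algebra of the compactly induced representation is isomorphic, as a $*$-algebra, to a direct summand of an algebra $\CH$, and that the canonical traces are proportional. By \cite{BHK},
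\begin{equation}\label{e:BHK}
\mathbf X=\int X\otimes\Pi_X\,d\mu(X)
\end{equation}
as a module over $\CH$ and $G$. Here $\Pi_X$ is the irreducible representation in $\mathfrak s$ which corresponds to $X$, and $\Pi_X=0$ if $X$ is not a module over the summand. The correspondence preserves Plancherel measures up to a constant, so it matches the discrete series. The operator $D_M$ commutes with $G$. For nonresonant parameters and $d(M)>0$, Theorem \ref{t:kernel} shows that its $L^2$-kernel is $\Pi_{X_M}$.

\begin{proof}[Proof of Corollary \ref{c:C}]
(1) Take the trivial representation of $I$ as the type \cite{B}. Then $\Sigma=1$, and $\mathbf X=\ell^2(G/I)$ is the space of square summable functions on the chambers. The parameters are powers of $p$, so Lemma \ref{l:GS} applies. The constant relating the Plancherel measures is $1/\mathrm{vol}(I)$. This proves the claim for harmonic sections.

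By Theorem \ref{t:kernel}, harmonic sections satisfy the gluing conditions and the differential equation pointwise. Conversely, let $\psi$ be a square integrable function on the building which does so. Green's formula applies to $\psi$ and $\varphi u$ when $u$ has finite support. So all $R_\varphi(\psi)$ vanish, and $\psi$ is harmonic.

(2) By \cite{F}, every Bernstein component has a type of the kind constructed by Kim and Yu. By \cite{AFMO1,AFMO2}, its Hecke algebra is the crossed product of the Hecke algebra of an affine Weyl group, whose parameters are powers of $p$, with a twisted group algebra of a group $\Sigma_0$ acting by diagram automorphisms. The isomorphism preserves supports. Since each double coset supports at most a line of functions, the involution and the trace are the standard ones, once the basis of the twisted group algebra is rescaled to be unitary.

Suppose that the component contains a discrete series representation. Then a multiple of the twisted regular representation of $\Sigma_0$ has a finite-dimensional subrepresentation, so $\Sigma_0$ is finite. Its twisted group algebra is a summand of $\bC[\Sigma]$ for a finite central extension $\Sigma$ of $\Sigma_0$. So \eqref{e:BHK} holds, and Theorem \ref{t:B}(1), Lemma \ref{l:GS} and Theorem \ref{t:kernel} give the result. For a supercuspidal component $V=0$ and $D_M=0$, and the statement reduces to compact induction.
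\end{proof}

\begin{example}
Consider a tree with valencies $q_0+1$ and $q_1+1$, and identify each edge with the interval $0<y<1$. For signs $\epsilon_0,\epsilon_1$ there is a spinor module in which $M^+$ is a line, on which the two simple reflections act by $\epsilon_0$ and $\epsilon_1$. Since $\tau(\varepsilon_s)=(1-q_s)/(1+q_s)$,
\[
d(M)=\frac{\epsilon_0}2\,\frac{1-q_0}{1+q_0}+\frac{\epsilon_1}2\,\frac{1-q_1}{1+q_1}.
\]
The even solutions of $D_M\psi=0$ are
\[
\psi=\bigl(\sin\tfrac{\pi y}2\bigr)^{-i\kappa_0\epsilon_0}\bigl(\cos\tfrac{\pi y}2\bigr)^{-i\kappa_1\epsilon_1}\,u,
\]
where $u$ is a function on the edges. The gluing condition at a vertex of type $j$ says that $u$ is constant on the adjacent edges if $\epsilon_j=1$, and has sum zero if $\epsilon_j=-1$.

The signs $(-1,-1)$ give the Steinberg representation, with $d(M)=(q_0q_1-1)/(q_0+1)(q_1+1)$. The signs $(-1,1)$ give $d(M)=(q_0-q_1)/(q_0+1)(q_1+1)$. This is the second discrete series representation when $q_0>q_1$, and it disappears for a homogeneous tree.
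\end{example}

\end{document}
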